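\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\Qb}{\overline{\QQ}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\MM}{\mathbf{M}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\lin}{\mathsf{l}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\con}{con}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ph}{ph}
\DeclareMathOperator{\reg}{reg}
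\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem*{cor*}{Corollary}
\theoremstyle{remark}
\newtheorem*{remarks*}{Remarks}

\title{On Zagier's conjecture for elliptic curves over ring class fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G40, 11G55, 19F27, 11F27}

\begin{document}

\begin{abstract}
Let $E$ be an elliptic curve over $\QQ$, and let $F$ be any subfield of a ring class field of an imaginary quadratic field, for instance a complex cubic field. We prove the weak forms of the conjectures of Zagier and Beilinson for $L(E/F,2)$. The elements of $K_2$ are symbols of Borcherds products, and the determinant of their regulators is computed by Serre duality on a Shimura variety for $\U(2,2)$.
\end{abstract}

\maketitle

\section*{Introduction}

Zagier's conjecture for an elliptic curve over a number field expresses the value of its $L$-function at $s=2$ as a determinant of elliptic dilogarithms \cite{Wi}. Over $\QQ$, its weak form is a theorem of Goncharov and Levin \cite{GL}, which rests on Beilinson's theorem on modular curves \cite{Be,SS}. Brunault extended it to base extensions to abelian number fields \cite{Br1}, and then to strongly modular $\QQ$-curves \cite{Br2}. In these cases, as in Deninger's work on complex multiplication \cite{De}, the $L$-function splits into factors with a simple zero at $s=0$, and each factor is a single regulator. Non-abelian base extensions were left open in \cite{Br1}. Here we treat all ring class fields of imaginary quadratic fields, where the factors have double zeros.

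Let $E$ be an elliptic curve over $\QQ$, and let $K \subset \CC$ be an imaginary quadratic field of discriminant $-d_K$. Let $H \subset \Qb \subset \CC$ be the ring class field of an order of $K$, and put $G=\Gal(H/K)$. Then $L(E/H,s)$ is the product of the Rankin--Selberg $L$-functions $L(E/K,\chi,s)$ over the characters $\chi$ of $G$.

Write $E(\CC)=\CC/(\ZZ+\tau_E\ZZ)$, compatibly with complex conjugation. Let $D_E$ be Bloch's elliptic dilogarithm and $J_E$ its companion, normalized as in \cite[\S 2]{Br1}. For a number field $F$, let $\mathcal{A}_{E/F}$ be the group of $\Gal(\Qb/F)$-invariant divisors on $E(\Qb)$ which satisfy the conditions a), b), c) of \cite[Thm 1.1]{GL}, namely the cubic condition, the conditions on local heights and the integrality conditions. For $\ell \in \mathcal{A}_{E/H}$, put
\[
D_\chi(\ell)=\sum_{\sigma \in G}\chi(\sigma)D_E(\ell^\sigma), \qquad J_\chi(\ell)=\sum_{\sigma \in G}\chi(\sigma)J_E(\ell^\sigma).
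\]

\begin{thm}\label{main}
There exist $\ell_1,\ell_2 \in \mathcal{A}_{E/H}$ and $r \in \QQ^\times$ such that, for every character $\chi$ of $G$,
\[
L(E/K,\chi,2)= r\,\frac{\pi^2}{\Im(\tau_E)}\,\det\begin{pmatrix} D_\chi(\ell_1) & J_\chi(\ell_1)\\ D_\chi(\ell_2) & J_\chi(\ell_2)\end{pmatrix}.
\]
\end{thm}

We obtain a formula over each subfield of $H$, Galois or not.

\begin{cor*}[Weak Zagier conjecture for $L(E/F,2)$]
Let $F \subset H$ have degree $d=r_1+2r_2$. Let $\iota_1,\ldots,\iota_{r_1+r_2}$ represent its archimedean places, the real ones coming first. There exist $\ell_1,\ldots,\ell_d \in \mathcal{A}_{E/F}$ such that
\[
L(E/F,2)\sim_{\QQ^\times}\frac{\pi^d}{\Im(\tau_E)^{r_2}}\det\Bigl(\bigl(D_E(\iota_j\ell_i)\bigr)_{j \leq r_1+r_2}\Bigm|\bigl(J_E(\iota_j\ell_i)\bigr)_{j>r_1}\Bigr)_{1 \leq i \leq d}.
\]
\end{cor*}

\begin{remarks*}
\begin{enumerate}
\item There is no hypothesis on $K$, on the order, on the reduction of $E$ or on root numbers.
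\item An abelian extension of $K$ lies in a ring class field as soon as it is generalized dihedral over $\QQ$ \cite[Thm 9.18]{Cox}. So the corollary applies to every complex cubic field and to its Galois closure.
\item As in the works quoted above, ``weak'' means that we do not prove that \emph{every} choice of divisors gives a rational multiple of the $L$-value.
\end{enumerate}
\end{remarks*}

Both statements come from the weak form of Beilinson's conjecture, including its integrality assertion. The notation is recalled in \S\ref{sec reg}.

\begin{thm}\label{beilinson}
For every subfield $F \subset H$, of degree $d$, there is a subspace $\mathcal{P}_{E/F} \subset H^2_{\mathcal{M}/\ZZ}(E_F,\QQ(2))$ whose image under the regulator map is a $\QQ$-structure of $H^1(E_F(\CC),\RR)^-$, with
\[
\det(\reg \mathcal{P}_{E/F})=L^{(d)}(E/F,0)\cdot\det H^1(E_F(\CC),\QQ)^-.
\]
\end{thm}

The proof uses the fourfold $S$ attached to the unitary group of signature $(2,2)$ over $K$. We show that the classes in its middle coherent cohomology, in weight two, come from functions on products of two modular curves. Taking Borcherds products in each variable turns such functions into symbols on a modular curve. These symbols extend to integral elements of $K_2$, whose regulators are Serre duality pairings with a theta lift. The Rallis inner product formula then computes their determinant.

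Several ideas come from earlier work. Symbols of Borcherds products and their residues were studied by Ma \cite{Ma}; see also the conjectures of Sreekantan \cite{Sr}. The principle that regulators govern rational structures on coherent cohomology appears in the work of Duke and Li in weight one \cite{DL}, and of Horawa and Prasanna on Siegel forms \cite{HP}. Our theta kernel is modelled on those of Kudla and Millson \cite{KuM}. The result of \S\ref{sec gen} is a coherent analogue of generation by modular symbols \cite{AR}, and is related to the bounds on cohomological dimension in \cite{BR,Fan}. The proof of integrality extends an argument of Schappacher and Scholl \cite{SS}.

Sections \ref{sec reg} and \ref{sec adelic} fix the setting. We prove the generation theorem in \S\ref{sec gen} and study Borcherds products in \S\ref{sec bor}. The elements of $K_2$ are constructed in \S\ref{sec K2}, and their regulators are computed in \S\ref{sec theta}. Section \ref{sec rat} concerns the rationality of the theta lift, and \S\ref{sec proof} completes the proofs. Some open questions follow.

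\section{The $L$-function and the regulator map of $E_F$}\label{sec reg}

An irreducible representation of $\Gal(H/\QQ)$ is either a character of order at most $2$, or is induced from a character $\chi$ of $G$ with $\chi^2 \neq 1$. Hence $L(E/F,s)$ is a product of quadratic twists of $L(E,s)$ and of functions $L(E/K,\chi,s)=L(E/K,\chi^{-1},s)$. Their functional equations have sign $\pm1$ and give
\begin{equation}\label{fe}
L(E/F,2)\sim_{\QQ^\times}\pi^{2d}L^{(d)}(E/F,0).
\end{equation}

For a curve $C$ over a number field, $H^2_{\mathcal{M}/\ZZ}(C,\QQ(2)) \subset K_2(C)\otimes\QQ$ is the image of $K_2$ of a proper regular model. We call its elements \emph{integral}. Put $d^c=i(\db-\partial)$ and $\eta\{f,g\}=\log|f|\,d^c\log|g|-\log|g|\,d^c\log|f|$. The regulator is defined by
\[
\int\reg(\xi)\wedge\omega=\frac1{2\pi}\int\eta(\xi)\wedge\omega
\]
for all harmonic $1$-forms $\omega$. It vanishes on symbols with a constant entry. Integrality and regulators are compatible with finite pull-back and push-forward.

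Let $\xi=\sum\{f_i,g_i\}$ on $E(\CC)$, and let $\ell$ be the sum of the convolutions of $\operatorname{div}f_i$ with $[-1]^*\operatorname{div}g_i$. By \cite[\S3]{Br1},
\begin{equation}\label{regE}
\reg(\xi)=-\frac1{2\pi}\Bigl(D_E(\ell)\,\eta^-+\frac{J_E(\ell)}{2\Im(\tau_E)}\,\eta^+\Bigr),
\end{equation}
where $\eta^\pm$ generates the $\pm$-eigenspace of complex conjugation $c$ on $H^1(E(\CC),\QQ)$. If $\xi$ is an integral element on $E_F$, then a multiple of $\ell$ lies in $\mathcal{A}_{E/F}$ \cite{GL}.

The complex points of $E_H$ over $K$ form $E(\CC)\times G$. Put
\[
W=H^1(E(\CC)\times G,\CC)=H^1(E(\CC),\CC)\otimes\CC[G].
\]
We identify $H^1(E_H(\CC),\RR)^-$ with $W_\RR$. Let $F_\infty$ be the involution of $W$ induced by $c$ on $E(\CC)$ and by inversion on $G$. The complex conjugation in $\Gal(H/\QQ)$ acts on $W$ by $-F_\infty$.

\section{Modular varieties in the adelic setting}\label{sec adelic}

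We write $e(t)=\exp(2\pi it)$, $\N$ for the norm of $K$, and $\FF$ for the usual fundamental domain of $\SL_2(\ZZ)$ in the upper half-plane $\h$. Let $A_k$ be the space of weakly holomorphic modular forms of weight $k$ and of arbitrary congruence level.

\subsection*{The curve}
Write $\mathcal{O}_K=\ZZ+\ZZ z_0$ with $z_0\in\h$. Embed $K$ in $M_2(\QQ)$ so that $t\in K$ multiplies the column vector $(z_0,1)$ by $t$. Let $V=M_2(\QQ)$ with the quadratic form $Q=\det$, and put $V_f=V\otimes\A_f$. Right multiplication by $K$, which we write as scalar multiplication, makes $V$ a split Hermitian plane. For $x=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ and $z,z'\in\h$, with imaginary parts $y,y'$, put
\[
\lin_x(z,z')=z(cz'+d)-(az'+b),\qquad x^-=\frac{\lin_x(z,z')}{2\sqrt{yy'}},\qquad x^+=\frac{\lin_x(\bar z,z')}{2\sqrt{yy'}}.
\]
Then $Q(x)=|x^+|^2-|x^-|^2$. For $Q(x)>0$, let $Z(x)\subset\h^2$ be the curve $\lin_x=0$. Unless $z'$ is mentioned we take $z'=z_0$, and then $x\mapsto x^\pm$ is $K$-linear.

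The group of pairs $(g,t)\in\GL_2\times K^\times$ with $\det g=\N t$ acts on $V$ by $x\mapsto gxt^{-1}$, and its quotient by the scalars is $\U(V)$. Let $X$ be its compactified Shimura curve over $K$, at a small level $U\subset\U(V)(\A_f)$. Away from the cusps,
\[
X(\CC)=\U(V)(\QQ)\backslash\h\times\U(V)(\A_f)/U.
\]
The geometric components of $X$ are modular curves, and $z\mapsto(z,z_0)$ maps $X$ to the Shimura variety of $\mathrm{GSpin}(V)$. The map $[z,g,t]\mapsto([z,g],[t])$ and a modular parametrization of $E$ give a finite $K$-morphism $\varpi:X\to E_H$. Through $\varpi^*$ we regard $W$ as a space of harmonic forms in $H^1(X_\infty)=\varinjlim_U H^1(X(\CC),\CC)$. Integrals over $X$ are multiplied by the volume of $U$ for a fixed $\QQ$-valued Haar measure.

\subsection*{The fourfold}
Let $\GG'=\U(2,2)$ be the quasi-split unitary group of $K^4$, with standard basis $e_1,\ldots,e_4$, and let $\GG=\mathrm{SU}(2,2)$. These groups act on
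\[
\mathcal{D}=\{Z\in M_2(\CC):Y=(Z-Z^*)/2i>0\}.
\]
The diagonal entries of $Z$ and $Y$ are $\tau_j$ and $y_j$, and $q_j=e(\tau_j)$. We identify $\h^2$ with the diagonal matrices, on which $\SL_2\times\SL_2\subset\GG$ acts. Let $n(b)$ be the translation by a Hermitian matrix $b$, and put
\[
m(a)=\diag(a,a^{*-1}),\qquad w=m\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right).
\]
Let $P\subset\GG$ be the stabilizer of $Ke_1$. An element $p\in P$ acts on $e_1$ by a scalar $a_1(p)$, and on $\tau_2$ through an element $g(p)\in\U(1,1)$. Let $B\subset P$ be the stabilizer of $Ke_1+Ke_2$. Its second eigenvalue $a_2$ satisfies $a_1a_2\in\QQ^\times$ on rational points.

Let $\Gamma\subset\GG(\ZZ)$ be a principal congruence subgroup of sufficiently large level, and $S=\Gamma\backslash\mathcal{D}$. Let $\LL$ be the line bundle with automorphy factor $\det(CZ+D)$, so that the canonical bundle is $\LL^4$. We let $\gamma\in\GG'$ act on $\LL^2$ through $\det(CZ+D)^2/\det\gamma$.

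On a toroidal compactification with boundary $\partial$, put $\HH=H^2(\LL^2(-\partial))$, and let $\HH_!$ be its image in $H^2(\LL^2)$. We use the following results of Harris \cite{Ha}. The groups $\HH$ and $H^2(\LL^2)$ are computed by forms of rapid decay and of moderate growth respectively. Harmonic cusp forms inject into $\HH_!$, and every class in $\HH_!$ is represented by a square-integrable harmonic form.

We have $\GG=\mathrm{Spin}(L)$, where $L$ is the sum of $(K,\N)$ and two hyperbolic planes. The canonical models for $\mathrm{GSpin}(L)$ give $\QQ$-structures on $S$, $\LL$ and $\HH$, for which a modular form is rational exactly when its Fourier coefficients are. Thus the maps $Z\mapsto aZa^*$ for $a\in\GL_2(K)$, $Z\mapsto\nu Z$ for $\nu\in\QQ_{>0}$, and $Z\mapsto Z^t$ are defined over $\QQ$. So is the Serre duality pairing
\[
\langle\cc,\alpha\rangle=\frac{\sqrt{-d_K}}{[\GG(\ZZ):\Gamma]}\int_S\cc\wedge\alpha\wedge dZ,
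\]
where $dZ$ is the product of the differentials of the four entries. Indeed, $(2\pi i)^4\sqrt{-d_K}\,dZ$ is a rational multiple of a product of four forms $d\log e(\tr TZ)$. If $\sigma\in\Aut(\CC)$ has cyclotomic character $t$, then for $\gamma\in\GG(\A_f)$
\[
\sigma(\cc|\gamma)=\sigma(\cc)|\gamma^\sigma,\qquad\gamma^\sigma=\diag(1,1,t,t)^{-1}\,\gamma\,\diag(1,1,t,t).
\]

\subsection*{The Weil representation}
We regard $x=(x_1,x_2)\in V^2$ and $x^\pm\in\CC^2$ as columns. The Gram matrix of $x$ is $T(x)=x^+x^{+*}-x^-x^{-*}$. We write the Weil representation of $\GG'$ on $\Sch(V_f^2)$, with trivial splitting characters, as a right action $\varphi\mapsto\varphi_\gamma$. On rational points,
\[
\varphi_{n(b)}(x)=e(\tr bT(x))\varphi(x),\qquad\varphi_{m(a)}(a^*x)=\N(\det a)\varphi(x).
\]
Since $V$ is split, we have $\sigma(\varphi_\gamma)=(\sigma\varphi)_{\gamma^\sigma}$. We use the same notation for the action of $\U(1,1)$ on $\Sch(V_f)$.

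\section{A generation theorem in coherent cohomology}\label{sec gen}

\begin{pro}\label{generation}
Let $\cc\in\HH$. There is a finitely supported family $(\Phi_\gamma)_{\gamma\in\Gamma\backslash\GG(\QQ)}$ in $A_0\otimes A_0$ with the following properties.
\begin{enumerate}
\item $\Phi_{\gamma\delta}=\Phi_\gamma\circ\delta$ for $\delta\in\SL_2(\ZZ)^2$, and $\Phi_{\gamma w}(\tau_1,\tau_2)=-\Phi_\gamma(\tau_2,\tau_1)$.
\item For every $\db$-closed $\LL^2$-valued $(0,2)$-form $\alpha$ with compact support on $S$,
\begin{equation}\label{gysin}
\langle\cc,\alpha\rangle=\sum_\gamma\int_{\FF^2}\Phi_\gamma\cdot(\alpha|\gamma)\wedge d\tau_1\wedge d\tau_2.
\end{equation}
\item If $\cc$ is rational, then $\sigma(\Phi_\gamma)=\Phi_{\gamma^\sigma}$ for all $\sigma\in\Aut(\CC)$.
\end{enumerate}
\end{pro}

View $\mathcal{D}$ as the space of negative planes in $L_\RR$. A positive definite subspace $U\subset L$ defines a subvariety $S_U$ of codimension $\dim U$, which is compact if and only if $U^\perp$ is anisotropic. Any finitely many $S_U$ are embedded once $\Gamma$ is small. Their intersections are then disjoint unions of smooth subvarieties of the same kind.

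We say that $U$ and $S_U$ are \emph{split} if $U^\perp$ contains an isotropic plane. A split divisor is a Siegel threefold. By Witt's theorem, the split surfaces are the images of the $\GG(\QQ)$-translates of $\h^2$. In particular they are affine.

\begin{lem}\label{ample}
For small $\Gamma$, there is a holomorphic modular form of positive weight on $S$ whose divisor is supported on split divisors.
\end{lem}

\begin{proof}
Use the lattice obtained by adding two unimodular hyperbolic planes to $\mathcal{O}_K$. For $a\neq0$ in the inverse different, the Heegner divisor of index $(\N a,a)$ is a sum of split divisors, by Witt's theorem. By \cite{Bo1,Bo2}, it suffices to find rational numbers $n_a\geq0$, almost all but not all zero, such that $\sum n_ac_g(\N a,a)=0$ for all cusp forms $g$ of weight $3$ for the Weil representation of this lattice.

These cusp forms have a rational basis \cite{McG}. If no such $n_a$ exist, convex separation gives a form $g$ whose coefficients $c_g(\N a,a)$ are non-negative and not all zero. Let $(\vartheta_\mu)$ be the theta series of $\mathcal{O}_K$. Integrate $\Im(\tau)\sum g_\mu\bar\vartheta_\mu$ against the completed Eisenstein series of weight $2$ and level $1$, which is entire in $s$. By unfolding,
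\[
\Gamma(s+1)^2\cdot\zeta(2s)\sum_ac_g(\N a,a)(\N a)^{-s-1}
\]
is entire. The Dirichlet series after the gamma factor has non-negative coefficients, is entire and vanishes at $s=-1$. By Landau's theorem it converges everywhere, so it is zero. This is a contradiction.
\end{proof}

Call $f\in A_{-k}$ \emph{small} if $f\Delta^{k/2}$ is a cusp form.

\begin{lem}\label{small}
For $k\geq1$, the $\SL_2(\QQ)$-translates of small forms span $A_{-k}$.
\end{lem}

\begin{proof}
For $\gamma\in\SL_2(\QQ)$, the order in $q$ of the pole of $f|\gamma$ depends only on the first column $e$ of $\gamma$. Call it $m_f(e)$, and put $A(h)=\{f:m_f<kh/2\}$ for a function $h$. For a lattice $\Lambda\subset\QQ^2$ of covolume $1$, put $h_\Lambda(e)=t^2$, where $e/t$ is primitive in $\Lambda$. The span $A'$ in question contains every $A(h_\Lambda)$.

Enumerate the orbit of $\ZZ^2$ under $\SL_2(\ZZ[1/2])$ as $\Lambda_0,\Lambda_1,\ldots$, so that each $\Lambda_n$ with $n>0$ is at distance $2$ from an earlier one in the $2$-adic tree. Put $h_n=\max_{i\leq n}h_{\Lambda_i}$. Then $A_{-k}=\bigcup A(h_n)$. By Serre duality, the quotient
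\[
A(h_n)/\bigl(A(h_{n-1})+A(h_{\Lambda_n})\bigr)
\]
embeds in the dual of the space of forms of weight $k+2$ which vanish to order at least $\frac k2\min(h_{n-1},h_{\Lambda_n})$ at the cusps.

If $\Lambda$ and $\Lambda'$ are at distance $2$, then $h_{\Lambda'}$ takes the values $\frac14,1,4$ on the primitive vectors of $\Lambda$, with densities $\frac23,\frac16,\frac16$. So the mean order of vanishing is at least $k/4$, while the valence formula allows at most $(k+2)/12$. The quotient is therefore zero for $k\geq2$, which proves the lemma in that case.

For $k=1$ each quotient has dimension at most $1$. The perfect groups $\SL_2(\ZZ_5)$ and $\SL_2(\ZZ_7)$ thus act trivially on $A_{-1}/A'$, and so does their normal closure $\mathcal{G}=\SL_2(\QQ_5)\times\SL_2(\QQ_7)$. It remains to show that a $\mathcal{G}$-invariant linear form $\lambda$ on $A_{-1}$ is zero. Consider the exact sequence
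\[
0\to A_{-1}\to\mathcal{Q}\to S_3^\vee\to0,
\]
where $\mathcal{Q}$ is the space of principal parts at all cusps and $S_3^\vee$ is the smooth dual of the cusp forms of weight $3$. The last term is a direct sum of modules $\pi_5\otimes\pi_7$ with both factors irreducible and non-trivial. Hence the push-out of the sequence by $\lambda$ splits: the vectors of non-trivial $\SL_2(\ZZ_5)$-type generate a complement to $\CC$. So $\lambda$ extends to an invariant form on $\mathcal{Q}$. But $\mathcal{Q}$ is induced from the span of the $q^{-m}$ with $m>0$, which has no coinvariants under $5$-adic translations. Thus $\lambda=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{generation}]
We show that the image of $\cc$ in $H^2(S,\LL^2)$ is a sum of Gysin images of regular functions on split surfaces. This gives (2). Then (1) and (3) follow by averaging, the Gysin maps being algebraic. Thanks to the trace, we may shrink $\Gamma$ at will.

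Write $H^q_C=H^q_C(S,\LL^2)$ for Zariski cohomology with supports in $C$. If $C$ is smooth of codimension $r$, then $H^q_C$ is the $H^{q-r}$ of a quasi-coherent sheaf supported on $C$. So $H^4_C=0$ if $C$ is connected and non-compact, and $H^3_C=0$ if $C$ is a split surface.

On a Siegel threefold we have Igusa's cusp form $\Delta_5$ of weight $5$. Its divisor is a reduced disjoint union of split surfaces, with affine complement. Hence $H^3_C=0$ also for a split divisor $C$, and $H^2_C$ is generated by the groups $H^2_D$ for split surfaces $D\subset C$.

\emph{Step 1: $\cc$ is a sum of classes supported on single split surfaces.}
By Grauert--Riemenschneider vanishing, $\HH$ is the $H^2$ of a coherent sheaf on the minimal compactification. By Lemma \ref{ample}, $\cc$ therefore comes from $H^2_Z$, where $Z$ is a union of split divisors $Z_i=S_{u_i}$. Consider the Mayer--Vietoris spectral sequence
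\[
E^1_{p,q}=\bigoplus_{i_0,\ldots,i_p}H^q_{Z_{i_0}\cap\cdots\cap Z_{i_p}}\Longrightarrow H^{q-p}_Z,
\]
in the direct limit over smaller $\Gamma$ and larger sets of split divisors. It suffices to show that $E^2_{2,4}=E^2_{1,3}=0$.

For $E^2_{2,4}$, let $C$ be a compact component of $Z_0\cap Z_1\cap Z_2$. It is a curve $S_U$ with $U=\langle u_0,u_1,u_2\rangle$. Choose a rational negative plane $x\subset U^\perp$, an isotropic plane $I\subset u_0^\perp$ and an isotropic vector $e\in\langle u_1,u_2\rangle^\perp$. Since $\dim(x+I+\QQ e)\leq5$, some $u_3\neq0$ is orthogonal to all three. It is positive and spans a split line. The spaces $\langle u_i,u_j,u_3\rangle^\perp$ for $i<j\leq2$ are isotropic, so the corresponding subvarieties have $H^4=0$. Since $C\setminus\{x\}$ is affine, $H^4_x\to H^4_C$ is onto. Hence $H^4_C$ is in the image of $d^1$.

For $E^2_{1,3}$, let $\Sigma$ be a non-split component of $Z_0\cap Z_1$. The form $\Delta_5$ of $Z_0$ cuts out on $\Sigma$ a smooth curve with affine complement. So $H^3_\Sigma$ is generated by groups $H^3_C$, where $C=S_U$ is a curve lying in a split surface. Then $U^\perp$ contains an isotropic vector. Extend it to isotropic planes $I_0\subset u_0^\perp$ and $I_1\subset u_1^\perp$, and choose $u_2\neq0$ orthogonal to $U^\perp+I_0+I_1$, which has dimension at most $5$. Then $u_2\in U$, and $\langle u_0,u_2\rangle$ and $\langle u_1,u_2\rangle$ are split. The corresponding subvarieties have $H^3=0$, so the image of $H^3_C$ is in the image of $d^1$.

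\emph{Step 2: removing normal derivatives.}
A split surface $D=S_U$ has normal bundle $U\otimes\LL^{-1}$. So $H^2_D$ is filtered by the order $k\geq0$ of normal derivatives, with graded pieces $H^0(D,\LL^{-k})\otimes\operatorname{Sym}^kU$. Order $0$ gives the Gysin classes. The powers $v^k$ with $v\in U$ span $\operatorname{Sym}^kU$, and $v$ is the normal direction of $D$ in a Siegel threefold $Z$. Using the Gysin map $H^1(Z,\LL)\to H^2(S,\LL^2)$ and induction on $k$, we are reduced to the following assertion.

Let $k\geq1$. A class of order $k$ in $H^1_D(Z,\LL)$, with leading term $f\otimes g\in A_{-k}\otimes A_{-k}$, is equal in $H^1(Z,\LL)$ to a sum of classes of smaller order along split surfaces.

The leading terms for which this holds at all small levels form a subspace stable under $\SL_2(\QQ)^2$. By Lemma \ref{small} we may assume that $f$ and $g$ are small. Let $\tilde Z$ be a resolution of the minimal compactification of $Z$ in which the closure $\tilde D$ of $D$ is smooth. The cusp form $f\Delta^{k/2}\otimes g\Delta^{k/2}$ is a section of $\Omega^2_{\tilde D}\otimes\LL^{5k-2}$. By Kawamata--Viehweg vanishing, it is the residue of a section $h$ of $\Omega^3_{\tilde Z}(\tilde D)\otimes\LL^{5k-2}$.

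The normal derivative of $\Delta_5$ along $D$ is a non-zero multiple of $\Delta^{1/2}\otimes\Delta^{1/2}$. So the meromorphic section $h/\Delta_5^k$ of $\LL$ has a pole of order $k+1$ along $D$, with leading term proportional to $f\otimes g$. Its other poles lie along the other components of $\Delta_5=0$ and have order at most $k$. The sum of its polar parts is zero in $H^1(Z,\LL)$, which proves the assertion.
\end{proof}

\section{Borcherds products}\label{sec bor}

The group $\U(1,1)(\QQ)$ acts on $\MM=A_0\otimes\Sch(V_f)$. Let $M$ be the subspace of $\SL_2(\ZZ)$-invariants. It is spanned by the space $M_\QQ$ of forms with rational coefficients \cite{McG}. For $f\in\MM$, let $f_0\in\Sch(V_f)$ be its constant term, and let $f[x]$ be the value at $x$ of its coefficient of $q^{-Q(x)}$. For $f\in M$ put
\[
\Theta_f(z,z')=\int^{\mathrm{reg}}_{\FF}\sum_{x\in V}f(\tau)(x)\,q^{Q(x)}e^{-4\pi v|x^-|^2}\,\frac{du\,dv}v\qquad(\tau=u+iv).
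\]
Here we integrate over $\FF_t=\FF\cap\{v\leq t\}$, discard a multiple of $\log t$ and let $t\to\infty$. For $f\in M_\QQ$, Borcherds' theorem \cite[Thm 13.3]{Bo1} gives
\[
\Theta_f=-\log\bigl(|\Psi_f|^2(yy')^{f[0]}\bigr)+\mathrm{const}\cdot f[0],
\]
where $\Psi_f$ is a rational power of a meromorphic modular form on $\h^2$. It has parallel weight $f[0]$ and divisor $\sum_{Q(x)>0}f[x]Z(x)$. By \cite[Thm A]{HMP}, the adelic translates of $f$ give a form defined over $\QQ$ on the Shimura variety of $\mathrm{GSpin}(V)$, up to a constant on each component.

Let $I\cong\QQ^2$ be the space of matrices with second row zero. It is an isotropic $K$-line. We normalize $\Psi_f$ by Borcherds' product formula. Up to roots of unity, its leading coefficient in $e(z)$ is then $\mathbf g(f_0|_I)(z')$. Here $\mathbf g$ is the Siegel distribution: it sends the characteristic function of $x+n\widehat\ZZ^2$ to the Siegel unit $g_{x/n}$ if $x\notin n\ZZ^2$, and that of $n\widehat\ZZ^2$ to $n^{-1}\Delta^{1/12}$. Put
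\[
\psi_f(z)=\Psi_f(z,z_0)\,\bigl(\Delta(z)\Delta(z_0)\bigr)^{-f[0]/12}\in\Qb(X(n))^\times\otimes\QQ,
\]
for $n$ sufficiently divisible. The divisor of $\psi_f$ is supported on cusps and CM points.

Let $\mathfrak{B}$ be the multiplicative $\QQ$-vector space of meromorphic modular forms on $\h^2$ of parallel weight whose divisors are supported on the $Z(x)$, modulo constants. By averaging over $\SL_2(\ZZ)$ and by linearity, $\Psi$ extends to a map $\MM\to\mathfrak{B}\otimes\CC$. An element of $\mathfrak{B}\otimes\CC$ is determined by the logarithm of its Petersson norm modulo constants. Off the divisor, a change in the heights of truncation at the cusps changes $\Theta_f$ by a constant. Hence
\begin{equation}\label{invariance}
\Psi_{f|\gamma}=\Psi_f\quad(\gamma\in\SL_2(\QQ)),\qquad\Psi_{f|m(\bar a)}=\Psi_f|(1,a)\quad(a\in K^\times).
\end{equation}
In particular, the restriction of $\Psi_f$ to $z'=z_0$ is invariant under $\U(1,1)(\QQ)$, modulo constants.

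We also need the arguments of CM values. Let $\arg$ denote the map $\CC^\times\to(\CC^\times/\RR^\times)\otimes\QQ$. Near $(i\infty,i\infty)$, a form $\Psi$ as above is a product of powers of $e(z)$, of $e(z')$, of binomials $e(rz)-\zeta e(r'z')$ with $\zeta$ a root of unity, and of a unit. Let $\ph(\Psi)$ be the argument of the constant term of the unit. Our normalization gives $\ph(\Psi_f)=0$.

The leading coefficient of $\Psi$ in $e(z)$ has no zero or pole on $\h$. It is therefore a constant times a product of powers of Siegel units and of $\Delta$ \cite{KL}, so its leading coefficients at all cusps have the same argument. It follows that $\ph$ is invariant under $\GL_2(\QQ)^+$ in the variable $z'$, and by symmetry in the variable $z$.

Fix $x^0\in V$ with $Q(x^0)>0$, and put $z_1=x^0z_0$. The curves $Z(x)$ through $(z_1,z_0)$ are those with $x\in K^\times x^0$. Write $\Psi=u\prod\lin_x^{n_x}$, with $u$ a unit at this point, and put
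\[
\lambda(\Psi)=\arg u(z_1,z_0)-\ph(\Psi).
\]
This is a linear map on $\mathfrak{B}$. It induces an $\SL_2(\QQ)$-invariant linear map $\lambda$ on $\MM$. For a positive definite subspace $U\subset V$, define the \emph{contraction}
\[
\con_U(f)=\sum_{x\in U}f(\tau)(x+\cdot)\,q^{Q(x)},
\]
which is a modular form with values in $\Sch(U^\perp\otimes\A_f)$.

\begin{lem}\label{phase}
If $f\in\MM$ and $\con_{Kx^0}(f)=0$, then $\lambda(f)=0$. For $f\in M$ and $a\in K^\times$, we have
\[
\lambda(f|m(\bar a))=\lambda(f)-\sum_{x\in Kx^0}f[x]\cdot\arg a.
\]
\end{lem}

\begin{proof}
Let $j(a,z')$ be the usual automorphy factor. The second assertion follows from (\ref{invariance}), since $\lin_x(z,az')j(a,z')=\lin_{ax}(z,z')$ and $j(a,z_0)=a$.

For the first, write $Kx^0=U_1\oplus U_2$ with orthogonal $\QQ$-lines $U_i$. Some theta series of $U_1$ is a rescaled Dedekind eta function. Dividing by it gives a form $\epsilon$ of weight $-1/2$, with values in $\Sch(U_1\otimes\A_f)$, whose contraction is $1$. Put $f_2=\epsilon\otimes\con_{U_1}(f)$. Then $\con_{U_1}(f-f_2)=0$ and $\con_{U_2}(f_2)=0$. These conditions are preserved by averaging and are defined over $\QQ$. So we may assume that $f\in M_\QQ$ and that $\con_{\QQ x}(f)=0$ for some $x\in K^\times x^0$.

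Then $\Psi_f$ has order $n=-f[0]$ along $Z(x)$, and the regularized integral vanishes on $Z(x)$. By the description of its singularities \cite[Thm 6.2]{Bo1}, the function $\Psi_f/\lin_x^n$ has constant absolute value on $Z(x)$, so it is constant there. Moving $Z(x)$ to the diagonal and letting $z\to i\infty$, we see that this constant has argument $\ph(\Psi_f)$. On $Z(x)$, the other $\lin_{x'}$ with $x'\in Kx^0$ are rational multiples of one another, and their exponents add up to zero. Hence $\arg u(z_1,z_0)=\ph(\Psi_f)$.
\end{proof}

\section{Construction of elements in $K_2$}\label{sec K2}

Fix a rational class $\cc\in\HH$, a family $(\Phi_\gamma)$ as in Proposition \ref{generation}, and a $\QQ$-valued $\varphi\in\Sch(V_f^2)$ fixed by $\Gamma$. Then
\[
\Phi=\sum_\gamma\Phi_\gamma\,\varphi_\gamma=\sum_if_i\otimes g_i
\]
is an antisymmetric element of $M_\QQ\otimes M_\QQ$. Put $\Phi[x]=\sum_if_i[x]g_i$. Let $\Phi^0_\gamma\in A_0$ be the constant term of $\Phi_\gamma$ in $q_1$, and put $g_\gamma=\Phi_\gamma^0\otimes\varphi_\gamma(0,\cdot)$.

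We regard fractional ideals as elements of $K^\times\otimes\QQ$. Let $n_1(\gamma)$ be the conjugate of the ideal generated by the coordinates of $\gamma e_1$. Let $n_{12}(\gamma)$ be the square root of the norm of the ideal generated by the coordinates of $\gamma(e_1\wedge e_2)$, and put $n_2=n_{12}/n_1$. For $p\in P(\QQ)$ and $b\in B(\QQ)$,
\[
n_1(\gamma p)=n_1(\gamma)\overline{a_1(p)},\qquad n_2(\gamma b)=n_2(\gamma)\overline{a_2(b)},\qquad n_{12}(\gamma w)=n_{12}(\gamma).
\]
Also $n_1(\gamma^\sigma)=n_1(\gamma)$, so the sum of the $g_\gamma$ over a fibre of $n_1$ lies in $M_\QQ$. We may therefore define
\begin{equation}\label{xi0}
\xi_0=\sum_i\{\psi_{f_i},\psi_{g_i}\}+2\sum_\gamma\{n_1(\gamma),\psi_{g_\gamma}\}\in K_2(\Qb(X(n)))\otimes\QQ.
\end{equation}

\subsection*{Relations at the boundary}
The class $\cc$ extends across the boundary of $S$, and this constrains the polar parts of the $\Phi_\gamma$. Fix $x^0$ and $z_1$ as above. For $a,b\in K$, let $C_\gamma(a,b)$ be $\varphi_\gamma(ax^0,bx^0)$ times the coefficient of $q_1^{-Q(ax^0)}q_2^{-Q(bx^0)}$ in $\Phi_\gamma$. Almost all these numbers vanish, and
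\begin{equation}\label{anti}
C_{\gamma w}(a,b)=-C_\gamma(b,a).
\end{equation}
Sums involving $C=C_\gamma(a,b)$ run over $\gamma,a,b$, subject to the stated conditions. Put $g=\sum_{a\neq0}\Phi[ax^0]$.

\begin{lem}\label{boundary}
\begin{enumerate}
\item For every function $h$ on $K^\times\otimes\QQ$,
\[
\sum_{a\neq0}C\,h(a/n_1)=0\qquad\text{and}\qquad\sum_{a=0,\,b\neq0}C\,h(b/n_2)=0.
\]
\item $\Theta_g(z_1,z_0)=\sum_{a\neq0}C\log\N n_2$.
\item $\sum_{a\neq0}\lambda\bigl(\Phi[ax^0]|m(\bar a)\bigr)=0$.
\item Let $\mathcal{N}\subset\Sch(V_f)$ be stable under $\U(1,1)(\QQ)$. Let $(v_\gamma)_{\gamma\in\Gamma\backslash\GG(\QQ)}$ be elements of $\Sch(V_f)/\mathcal{N}$ with $v_{\gamma p}=\N a_1(p)\cdot(v_\gamma)_{g(p)}$ for $p\in P(\QQ)$. Then $\sum_\gamma\Phi^0_\gamma\otimes v_\gamma$ is killed by every $\U(1,1)(\QQ)$-invariant linear form.
\end{enumerate}
\end{lem}

\begin{proof}
Call \emph{test family} a family of $\LL^2$-valued forms $\alpha_\gamma=h_\gamma\,d\bar\tau_2$, indexed by $\Gamma\backslash\GG(\QQ)$, with the following properties. First, $\alpha_{\gamma p}=\alpha_\gamma|p$ for $p\in P(\QQ)$. Second, $h_\gamma$ is smooth, is holomorphic in the entries other than $\tau_2$, and involves only finitely many powers $q_1^m$, all with $m\geq0$. Third, its support lies over a compact subset of the modular curve in $\tau_2$. We claim that
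\begin{equation}\label{test}
\sum_\gamma\int_\FF\mathrm{CT}(\Phi_\gamma\,\alpha_\gamma|_{\h^2})\wedge d\tau_2=0,
\end{equation}
where CT is the constant term in $q_1$. Indeed, the $\alpha_\gamma$ define a closed form near the boundary curves of $S$. Multiply it by a cutoff equal to $1$ close to these curves. We obtain a form $\alpha$ of moderate growth on $S$, with $\db\alpha$ compactly supported. As $\cc$ has rapid decay, $\langle\cc,\db\alpha\rangle=0$. Now apply (\ref{gysin}) and Stokes' formula on $\FF_t^2$. The two faces contribute equally, by the symmetry under $w$, and (\ref{test}) follows.

In what follows we discard the powers of $q_1$ which are too large to contribute. Let $\rho$ be a cutoff equal to $1$ near $0$, and put $\rho_\gamma=\rho(y_2\N n_2(\gamma)/t)$ with $t$ large. The family $(\rho_\gamma)$ is equivariant under $B(\QQ)$.

(1) We may assume that $h$ has finite support. With $x=(ax^0,bx^0)$, the forms
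\[
\sum_{a\neq0,\,b}h(a/n_1(\gamma))\,\varphi_\gamma(x)\,e(\tr T(x)Z)\,\db\rho_\gamma
\]
are equivariant under $B(\QQ)$. Summing their translates over $P(\QQ)/B(\QQ)$ gives a test family, and (\ref{test}) is the first identity. The terms with $a=0$, weighted by $h(b/n_2(\gamma))$, give the second.

(2) Take $z=z_1$ and consider
\[
\sum_{x_1\in K^\times x^0,\ x_2\in V}\varphi_\gamma(x)\,e(\tr T(x)Z)\,e^{-4\pi y_2|x_2^-|^2}\,\frac{d\bar\tau_2}{y_2}.
\]
This is equivariant under $P(\QQ)$, by the transformation law of the theta series in $x_2$. Cut it off by the $\rho_\gamma$ near the cusps in $\tau_2$. As $t\to\infty$, (\ref{test}) reads
\[
\Theta_g(z_1,z_0)+\sum_{a\neq0}C\,(\log t-\log\N n_2+\mathrm{const})=o(1),
\]
and $\sum_{a\neq0}C=0$ by (1).

(3) Compose $\lambda$ with a linear form, so that it is scalar. Let $P^1$ be the stabilizer of $e_1$, and put $m_a=m(\diag(\bar a^{-1},\bar a))$. Fix $\gamma_0$, and consider the pairs $(\gamma,a)$ with $\gamma m_a=\gamma_0p$ and $p\in P^1(\QQ)$. Let $g_{\gamma,a}\in\MM$ be the contribution of $\gamma$ to $\Phi[ax^0]$. Only finitely many of the elements $f=g_{\gamma,a}|m(\bar a)g(p)^{-1}$ are non-zero.

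By Lemma \ref{phase}, $\lambda(f)$ is an $\SL_2(\QQ)$-invariant linear function of $\con_{Kx^0}(f)$. On a finite-dimensional space of holomorphic sections, every linear form is integration against a smooth section of the dual bundle with compact support. So there is such a section $\upsilon$, on the modular curve attached to $\gamma_0$, for which $\lambda(f)$ is the mean value of $\langle\con_{Kx^0}(f),\upsilon\rangle$ for each of these $f$. Put
\[
\alpha^0=\sum_{x_2\in Kx^0}\bigl\langle\varphi_{\gamma_0}(x^0,x_2+\cdot),\upsilon(\tau_2)\bigr\rangle\,e(\tr T(x^0,x_2)Z)\,\frac{d\bar\tau_2}{y_2^2}.
\]
Let $\alpha_{\gamma_0p}=\alpha^0|p$ for $p\in P(\QQ)$, and let $\alpha_\gamma=0$ outside this double coset. The expression for $\alpha^0$ is equivariant under $P^1(\QQ)$ in the pair $(\varphi_{\gamma_0},\upsilon)$. Applying $m_a^{-1}$ replaces $(\tau_1,\tau_2)$ by $(\N a\cdot\tau_1,\tau_2/\N a)$, and
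\[
\N a\cdot\varphi_{\gamma m_a}(x^0,\cdot)=\varphi_\gamma(ax^0,\cdot)_{m(\bar a)}.
\]
Hence (\ref{test}) says that $\sum\lambda(g_{\gamma,a}|m(\bar a))=0$ over our pairs. Sum over $\gamma_0\in\Gamma\backslash\GG(\QQ)/P^1(\QQ)$.

(4) Argue as in (3), for each double coset $\Gamma\gamma_0P(\QQ)$, with $\alpha^0=\langle v_{\gamma_0},\upsilon(\tau_2)\rangle\,d\bar\tau_2/y_2^2$. The hypothesis on $v_\gamma$ says precisely that $\alpha^0|p=\langle v_{\gamma_0p},\upsilon|g(p)\rangle\,d\bar\tau_2/y_2^2$.
\end{proof}

Take $v_\gamma=\varphi_\gamma(0,\cdot)$ in (4). With (\ref{invariance}), this shows that
\begin{equation}\label{weight}
\Psi_{\Phi[0]}\text{ has weight $0$ and is constant on }z'=z_0.
\end{equation}

\subsection*{Tame symbols}

\begin{pro}\label{tame}
The tame symbols of $\xi_0$ vanish at all points of $\h$.
\end{pro}

\begin{proof}
Only the points $z_1$ matter. By antisymmetry, $\psi_g$ has order zero at $z_1$, and the first sum in (\ref{xi0}) has tame symbol $\psi_g(z_1)^2$. Write $[t]$ for $t\in K^\times\otimes\CC$ in additive notation. We must show that $\psi_g(z_1)$ equals
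\[
\mathbf e=\sum_{a=0,\,b\neq0}C\,[n_1].
\]
The second identity of Lemma \ref{boundary}(1), followed by (\ref{anti}), gives
\begin{equation}\label{e1}
\mathbf e=\sum_{a=0,\,b\neq0}C\,[n_{12}/b]=\sum_{a\neq0,\,b=0}C\,[a/n_{12}].
\end{equation}
The first identity of Lemma \ref{boundary}(1) and (\ref{anti}) then give
\begin{equation}\label{e2}
\mathbf e=-\sum_{ab\neq0}C\,[a/n_1]-\sum_{a\neq0,\,b=0}C\,[n_2]=\sum_{ab\neq0}C\,[b]-\sum_{a\neq0}C\,[n_2].
\end{equation}

By (\ref{weight}) we have $g[0]=0$. Let $z\to z_1$ in $\Theta_g$, and use $\int_1^\infty e^{-\epsilon v}dv/v=-\log\epsilon+\mathrm{const}+o(1)$. We get
\[
\log|\psi_g(z_1)|^2=\sum_{ab\neq0}C\log\N b-\Theta_g(z_1,z_0).
\]
By Lemma \ref{boundary}(2) and (\ref{e2}), $\psi_g(z_1)$ and $\mathbf e$ have the same absolute value.

Since $\lin_{bx^0}(z,z_0)=b\,\lin_{x^0}(z,z_0)$, we have
\[
\arg\psi_g(z_1)=\lambda(g)+\sum_{ab\neq0}C\arg b.
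\]
Lemmas \ref{phase} and \ref{boundary}(3) give $\lambda(g)=\sum_{a\neq0}C\arg a$. The sum $\sum_{ab\neq0}C\arg(ab)$ vanishes by (\ref{anti}). What remains is $\sum_{a\neq0,\,b=0}C\arg a$, which is $\arg\mathbf e$ by (\ref{e1}).
\end{proof}

By Weil reciprocity and the Manin--Drinfeld theorem, we can cancel the tame symbols at the cusps by adding symbols $\{\text{constant},\text{modular unit}\}$. We obtain $\xi_1\in K_2(X(n)_{\Qb})\otimes\QQ$.

\subsection*{Integrality}

\begin{pro}\label{integral}
The element $\xi_1$ is integral.
\end{pro}

\begin{proof}
Let $v$ be a valuation of $\Qb$ above $p$. We may assume that $n=p^kn'$ with $k\geq1$ and $n'\geq3$ prime to $p$. The special fibre of the Katz--Mazur model \cite[Ch. 13]{KM} is a union of Igusa curves indexed by $\mathbf P^1(\ZZ/p^k)$. Each passes through all the $s$ supersingular points, and they meet nowhere else.

Take a regular semistable model above this one. The divisors of the tame symbols of $\xi_1$ along the components form a cycle in the dual graph, and $\xi_1$ is integral at $v$ if this cycle is zero. Contracting the subgraphs above the supersingular points induces a surjection on $H_1$. It is an isomorphism, because both sides have rank $(s-1)(\#\mathbf P^1(\ZZ/p^k)-1)$. Indeed, the toric rank counts the forms of special type at $p$ \cite{Ca}, and the Steinberg representation has $\#\mathbf P^1(\ZZ/p^k)-1$ independent vectors of level $p^k$.

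So it suffices to show that the tame symbol along an Igusa curve $\mathcal{I}$ has the same order at any two supersingular points $\mathfrak{s},\mathfrak{s}'$. Its divisor has degree zero, so this order will be zero. After translating $\varphi$ by $\SL_2(\ZZ)$, we may assume that $\mathcal{I}$ contains the cusp $\infty$. For a function $\psi$, let $v_{\mathcal{I}}(\psi)$ be its valuation along $\mathcal{I}$. Let $\delta(\psi)$ be the difference of the orders at $\mathfrak{s}$ and $\mathfrak{s}'$ of its reduction on $\mathcal{I}$, after scaling by a constant. We must prove that
\begin{equation}\label{vertical}
\sum_iv_{\mathcal{I}}(\psi_{f_i})\,\delta(\psi_{g_i})+\sum_\gamma v(n_1(\gamma))\,\delta(\psi_{g_\gamma})=0,
\end{equation}
and that $\delta$ kills modular units.

Consider the tube of $\mathfrak{s}$, whose ends correspond to the Igusa curves. There $v(\psi)$ is a sum of Green functions with zero boundary values and of a harmonic function, which is determined by the valuations of $\psi$ along the Igusa curves. By Serre--Tate theory, the tubes of $\mathfrak{s}$ and $\mathfrak{s}'$ are isomorphic, compatibly with their ends. So the harmonic parts cancel in $\delta$, and up to a fixed factor
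\begin{equation}\label{delta}
\delta(\psi)=\Bigl(\sum_{z\to\mathfrak{s}}-\sum_{z\to\mathfrak{s}'}\Bigr)\ord_z(\psi)\,\mathbf m(z).
\end{equation}
Here the sums run over the points reducing to $\mathfrak{s}$ and $\mathfrak{s}'$, and $\mathbf m(z)$ is the harmonic measure of the end $\mathcal{I}$ seen from $z$. Thus $\delta$ kills modular units. If $p$ splits in $K$, our CM points are ordinary, and (\ref{vertical}) follows. Assume from now on that $p$ does not split.

Let $\mathcal{N}\subset\Sch(V_f)$ be the kernel of integration over $I_p=I\otimes\QQ_p$ in the $p$-adic variable. It is stable under $\U(1,1)(\QQ)$. We claim that the invariant linear form $f\mapsto\delta(\psi_f)$ vanishes on $A_0\otimes\mathcal{N}$.

A vector $x\in V$ with $Q(x)=m>0$ defines a quasi-isogeny of degree $m$ from the elliptic curve at $z_0$ to the one at $xz_0$. By strong approximation, its class at level $n$ is a pair of independent classes $(x^p,x_p)$ of vectors of norm $m$. A supersingular curve has a unique subgroup scheme of each $p$-power order. So the classes $x^p$ for which $xz_0$ reduces to $\mathfrak{s}$ correspond to the vectors of norm $m$ in the definite quaternary space $V_{\mathfrak{s}}$ of quasi-homomorphisms between the reductions. The spaces $V_{\mathfrak{s}}$ and $V$ agree away from $p$.

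In the limit over $k$, the harmonic measure seen from $xz_0$ is a probability measure on $\mathbf P^1(\QQ_p)$. It is invariant under $x_pK_p^\times x_p^{-1}$, which acts transitively, so it is the Poisson measure. Its density at $\infty$ is proportional to $|m|_p/|\N\beta(x_p)|_p$, where $\beta(x)=cz_0+d$ for $x$ with second row $(c,d)$. Counting the classes $x_p$ amounts to integrating against $|m|_p^{-1}dx/dQ$. So a Schwartz function $\phi_p\otimes\phi^p$ contributes to the first sum in (\ref{delta}) through the coefficients of
\begin{equation}\label{ss theta}
\sum_{x\in V_{\mathfrak{s}}}\mathcal{W}(Q(x))\,\phi^p(x)\,q^{Q(x)},\qquad\mathcal{W}(m)=\int_{Q(x)=m}\frac{\phi_p(x)}{|\N\beta(x)|_p}\,\frac{dx}{dQ}.
\end{equation}

Let $\hat\phi_p$ be the partial Fourier transform along $I_p$. It is a function on $K_p^2$, where $\SL_2(\QQ_p)$ now acts linearly. If $\int_{I_p}\phi_p=0$, then $\hat\phi_p(0)=0$, and
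\[
b\longmapsto\int_{K_p^\times}\hat\phi_p(b\beta,\beta)\,d^\times\beta
\]
is a locally constant function on $\mathbf P^1(\QQ_p)$. Its Fourier transform is $\mathcal{W}$. So $\phi_p\mapsto\mathcal{W}$ is an equivariant map to the Kirillov model $\Sch(\QQ_p)$ of the Steinberg representation. This model is also the space of functions of the norm in the Weil representation of $V_{\mathfrak{s}}\otimes\QQ_p$ \cite[\S4]{JL}.

Therefore (\ref{ss theta}) defines an equivariant map from $\mathcal{N}$ to holomorphic modular forms of weight $2$, and the constant term does not depend on $\mathfrak{s}$. Pair it with $f\in M\cap(A_0\otimes\mathcal{N})$. The residue theorem shows that the two sums in (\ref{delta}) are equal, which proves the claim.

Finally, CM points have potentially good reduction. So $v_{\mathcal{I}}(\psi_f)$ is the valuation of the leading coefficient of $\psi_f$, that is
\[
v_{\mathcal{I}}(\psi_f)=\mu(f_0),\qquad\mu(\phi)=v\bigl(\mathbf g(\phi|_I)(z_0)\,\Delta(z_0)^{-\phi(0)/12}\bigr).
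\]
A Siegel unit whose index does not have $p$-power order takes a $v$-unit value at $z_0$ \cite{KL}. Hence the distribution $\mu$ is supported on $I_p\times\{0\}$. The homogeneity of Klein forms and of $\Delta$ gives $\mu(\phi(\cdot/a))=\mu(\phi)-v(a)\phi(0)$ for $a\in K^\times$. Applying $\mu$ in the first variable, put
\[
v_\gamma=\mu(\varphi_\gamma)+v(n_1(\gamma))\,\varphi_\gamma(0,\cdot)\pmod{\mathcal{N}}.
\]
The unipotent radical of $P$ acts on $\varphi_\gamma$ by characters of $Q(x_1)$ and of the Hermitian product of $x_1$ and $x_2$, and by the shears $x_2\mapsto x_2+bx_1$. All these act trivially once $x_1\in I_p\times\{0\}$ and the $p$-component of $x_2$ is integrated over $I_p$. Under the Levi subgroup, the two terms involving $v(\bar a_1)$ cancel. So Lemma \ref{boundary}(4) applies, and gives (\ref{vertical}).
\end{proof}

Apply this construction to the translates of $\varphi$ under $\U(V)(\A_f)$. We obtain an element on each geometric component of $X$. By (\ref{weight}), the tensor $\sum\psi_{f_i}\otimes\psi_{g_i}$ is the restriction of $\sum\Psi_{f_i}\otimes\Psi_{g_i}$, modulo constants. By \cite[Thm A]{HMP}, the conjugates of our element over $K$ therefore differ from it by symbols with a constant entry. Their average is an integral element
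\[
\xi(\cc,\varphi)\in K_2(X)\otimes\QQ
\]
with the same regulator.

\section{The regulator and the theta lift}\label{sec theta}

In this section $dY$ stands for $\db Y=\frac i2dZ^*$, and $\sharp$ denotes the adjugate matrix. For $x\in V^2$ put $R=4\pi x^{-*}Yx^-$ and
\[
k(x,Y)=\frac{2\pi e^{-R}}{\det Y}\Bigl(x^{-*}(dY\wedge dY^\sharp)Yx^+\otimes\frac{dz}y-x^{+*}Y(dY^\sharp\wedge dY)x^-\otimes\frac{d\bar z}y\Bigr).
\]
For a harmonic form $\omega\in H^1(X_\infty)$ and $\varphi\in\Sch(V_f^2)$, define an $\LL^2$-valued $(0,2)$-form on $\mathcal{D}$ by
\[
\theta(\omega,\varphi)=\int_{[z,h]\in X}\sum_{x\in V^2}\varphi(h^{-1}x)\,e(\tr T(x)Z)\,k(x,Y)\wedge\omega.
\]

\begin{lem}\label{theta}
We have $\theta(\omega,\varphi)|\gamma=\theta(\omega,\varphi_\gamma)$ for $\gamma\in\GG'(\QQ)$. Only the $K$-bases $x$ of $V$ contribute to the sum, and $\theta(\omega,\varphi)$ is a harmonic cusp form.
\end{lem}

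\begin{proof}
Let $A=CZ+D$, and let $j$ be the automorphy factor of $\LL^2$. By the theta transformation formula, $\gamma$ changes the matrix
\[
\det Y\sum_x\varphi(x)\,x^+x^{-*}e(\tr T(x)Z)\,e^{-R}
\]
into $A(\cdot)A^*$, with $\varphi$ replaced by $\varphi_\gamma$. It changes $(dY\wedge dY^\sharp)Y/\det Y^2$ into $jA^{*-1}(\cdot)A^{-1}$. This treats the first term of $k$. The second is similar, with $ZC^*+D^*$ in place of $A^*$.

If $x_1$ and $x_2$ are proportional, the two terms of $k$ are multiples of $\partial_ze^{-R}$ and $\db_ze^{-R}$ by forms independent of $z$. They integrate to zero against $\omega$, by Stokes' formula. So all Fourier coefficients at all cusps are indexed by non-degenerate matrices, and $\theta$ is cuspidal. By \cite{Pr}, its infinitesimal character is $(\frac12,-\frac12,\frac12,-\frac12)$. This is the infinitesimal character attached to $\LL^2$, so the Laplacian kills $\theta$.
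\end{proof}

\begin{pro}\label{regulator}
There is an absolute constant $r_0\in\QQ^\times$ such that for all $\omega$,
\[
\int_X\eta(\xi(\cc,\varphi))\wedge\omega=r_0\,\langle\cc,\theta(\omega,\varphi)\rangle.
\]
\end{pro}

\begin{proof}
Write $\theta=\theta(\omega,\varphi)$. To apply (\ref{gysin}), we need a primitive of $\theta$ near the boundary.

Near a point cusp, moved to infinity, write $\theta=\sum_Te(\tr TZ)k_T(Y)$. The forms $k_T$ are closed. Integrating them along the rays $tY$, $t\geq1$, gives a primitive $\beta$ of $\theta$. Let $\rho(Y)$ be an invariant cutoff with bounded invariant derivatives, equal to $1$ near the cusp and supported in a small neighbourhood of it. Then $\theta_1=\theta-\db(\rho\beta)$ vanishes near the point cusps.

Near a boundary curve, moved to the one attached to $P$, expand $\theta_1$ in powers of $q_1$. Integrating the coefficients along the half-lines $Y+\diag(t,0)$, $t\geq0$, gives a primitive $\beta'$ of $\theta_1$, which also vanishes near the point cusps. Both constructions commute with the relevant parabolic subgroups. Put $y^\flat=\det Y/y_2$, let $\rho'$ be a cutoff equal to $1$ for large arguments, and put
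\[
\alpha=\rho\beta+\rho'(y^\flat)\beta'.
\]

We check convergence, using invariant norms on forms in $Y$. Put $R^+=x^{+*}Yx^+$. Then $k\ll(R^+R)^{1/2}e^{-R}$, and the radial integral of $k$ is $\ll(R^+/R)^{1/2}e^{-R}$. If $x$ is a basis in a fixed lattice, then $R^+R\gg|\det T(x)|\det Y\gg\det Y$. So both are bounded by
\[
\mathbf b(x,Y)=\bigl((R^+)^{1/2}(1+R)^{1/2}+R^+\det Y^{-1/2}\bigr)e^{-R}.
\]
Along the half-line, $R$ increases by $4\pi t|x_1^-|^2$, and $R^+$ grows at most by the factor $1+t/y^\flat$, which is the factor by which $\det Y$ grows. Hence
\[
\int_0^\infty\mathbf b(x,Y+\diag(t,0))\,\frac{dt}{y^\flat+t}\ll\mathbf b(x,Y)\,(y^\flat|x_1^-|^2)^{-1/2}.
\]
Since $x_1\neq0$, the function $1/|x_1^-|$ is locally integrable on $\h$. Also $\omega$ decays exponentially at the cusps, and $|e(\tr TZ)|e^{-R}$ is a Gaussian in $x$. So all our sums and integrals converge absolutely, together with their derivatives. The form $\alpha$ has moderate growth, and $\theta-\db\alpha$ has compact support. Therefore
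\[
\langle\cc,\theta\rangle=\lim_{t\to\infty}\sum_\gamma\int_{\FF_t^2}\Phi_\gamma\cdot\bigl((\theta-\db\alpha)|\gamma\bigr)\wedge d\tau_1\wedge d\tau_2.
\]

We claim that $\db\alpha$ contributes nothing. By Stokes' formula and symmetry, it suffices to treat the face $y_1=t$. On this face $\alpha=\beta$ for large $y_2$, while $\alpha=\rho\beta+\beta'$ for bounded $y_2$. Split $\Phi_\gamma$ into its polar and bounded parts in each large variable $\tau_j$, and integrate over $\Re\tau_j$. A polar term selects the $x_j$ of one positive norm and cancels $q_j^{Q(x_j)}$. In the bounded part we keep the full Gaussian in $x_j\neq0$. In all cases the factor in front of $e^{-R}$ in $\mathbf b$ is $O(t^{1/2})$, at the cost of halving the exponents. For $Q(x_1)>0$ we have
\[
\int_\h e^{-t|x_1^-|^2}\bigl(1+(t|x_1^-|^2)^{-1/2}\bigr)\,d\mu\ll t^{-1},
\]
where $d\mu$ is hyperbolic area. The sum over $x_2$ has moderate growth on $X$ and is absorbed by $\omega$. The full Gaussian in $x_1$ contributes less than any power of $t$. So the face contributes $O(t^{-1/2}\log t)$, which proves the claim.

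On $\h^2$, put $\epsilon_j=e^{-4\pi y_j|x_j^-|^2}$. Since $\partial_z|x_j^-|^2=\frac i2\overline{x_j^-}x_j^+\,dz/y$, we find
\[
k=\frac{dy_1\wedge dy_2}{y_1y_2}\otimes(\epsilon_1d^c\epsilon_2-\epsilon_2d^c\epsilon_1).
\]
Restore the terms with $x_1,x_2$ proportional, which contribute zero. The integral over $\FF_t^2$ then factors into truncated lifts of $f_i$ and $g_i$. Their constants $f[0]\log t$ do not matter, since $\int d^cu\wedge\omega=0$ for a function $u$. Apart from these constants, the lifts have at most logarithmic singularities and moderate growth, uniformly in $t$, and their derivatives have at most simple poles. By dominated convergence,
\[
\langle\cc,\theta\rangle=\pm\int_X\sum_i(\Theta_{f_i}d^c\Theta_{g_i}-\Theta_{g_i}d^c\Theta_{f_i})\wedge\omega.
\]
By (\ref{weight}), we may replace each $\Theta_f$ by $-2\log|\psi_f|$. This proves the proposition.
\end{proof}

\section{Rationality of the theta lift}\label{sec rat}

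Let $\Sigma$ be a finite set of primes containing $2$, the bad primes of $E$ and the primes dividing the discriminant of our order. Let $\mathbf L\in\RR[G]^\times$ be the element whose value at $\chi$ is $L^\Sigma(E/K,\chi,2)$, the $L$-value without its Euler factors above $\Sigma$.

\begin{pro}\label{rallis}
There are $\QQ$-valued $\varphi,\varphi'\in\Sch(V_f^2)$ such that for all $\omega,\omega'\in W$,
\[
\langle\theta(\omega,\varphi),\theta(\omega',\varphi')\rangle=\pi^{-2}\int_{E(\CC)\times G}\mathbf L\omega\wedge c^*\omega'.
\]
\end{pro}

\begin{proof}
Let $\varepsilon=\diag(-1,1)$. The substitution $(x,z)\mapsto(\varepsilon x,-\bar z)$ exchanges $x^+$ and $-x^-$, and conjugates $e(\tr TZ)e^{-R}$. The corresponding involution $[z,g,t]\mapsto[-\bar z,\varepsilon g\varepsilon,t]$ of $X(\CC)$ acts on $W$ as $c^*$. We take $\varphi'(x)=\varphi(\varepsilon x)$.

Let $\Omega^+=dY\wedge dY^\sharp$ and $\Omega^-=dY^\sharp\wedge dY$. Entries of $\Omega^+$ and of $\Omega^-$ have zero exterior product. For matrices $N,N'$ with traceless parts $N_0,N_0'$,
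\[
\tr(\Omega^\pm N)\wedge\tr(\Omega^\pm N')=\mp4\tr(N_0N_0')\,dy_1\wedge dy_2\wedge dy_{12}\wedge dy_{21}.
\]
So we may assume that $\omega$ and $\omega'$ have the same Hodge type. Then $\theta(\omega,\varphi)\wedge\theta(\omega',\varphi')\wedge dZ$ is a rational multiple of the pointwise Hermitian product of $\theta(\omega,\varphi)$ and $\theta(\overline{c^*\omega'},\varphi)$, times the invariant measure. The multiples for the two Hodge types are opposite. The Petersson product of $\omega$ and $\overline{c^*\omega'}$ is $\pm i\int\omega\wedge c^*\omega'$, also with opposite signs for the two types.

The cuspidal representations of $\U(V)$ generated by $W$ have zero theta lift to $\U(0)$ and to $\U(1,1)$. Indeed, the Fourier coefficients of the second lift are periods over unipotent groups or over groups $\U(1)$, and the weight two discrete series has no vector fixed by such a $\U(1)(\RR)$. So the Rallis inner product formula \cite[Thm 1.2]{GQT} applies. For Tamagawa measures, it states that
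\[
(\theta(\phi_1,f_1),\theta(\phi_2,f_2))=2\int_{\U(V)(\A)}(h\phi_1,\phi_2)\,\overline{(hf_1,f_2)}\,dh,
\]
the integral being absolutely convergent in our case.

Outside $\Sigma$, take for $\varphi_p$ the characteristic function of $M_2(\ZZ_p)^2$. By \cite[Thm 3.1]{Li}, these places contribute
\[
L^\Sigma(E/K,\chi,2)\big/\bigl(L^\Sigma(\epsilon_K,3)\,\zeta^\Sigma(4)\bigr),
\]
where $\epsilon_K$ is the quadratic character of $K$. The denominator lies in $\pi^7\sqrt{d_K}\,\QQ^\times$.

For $p\in\Sigma$, take the characteristic function of $U_pB_p$, where $U_p$ is a compact open subgroup fixing $W$ and $B_p$ is a small neighbourhood of a basis of $V_p$. The group $\U(V_p)$ acts freely and properly on bases. So the matrix coefficient is a positive rational multiple of the characteristic function of $U_p$.

At infinity, the Schwartz functions are the entries of $\pi(x^\pm x^{\mp*})_0$ times the Gaussian. For an element moving the base point by a distance $2t$, the sum of their matrix coefficients is a positive rational multiple of $\cosh^{-6}t$. The matrix coefficient of a vector of weight two is $\cosh^{-2}t$. For the measure $\pi^{-1}d\mu$, the local factor is thus a rational multiple of $\int_0^\infty\cosh^{-8}t\,\sinh2t\,dt=\frac13$, the same for both types.

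It remains to compare measures. The Tamagawa measure of $\U(V)$ induces a rational multiple of $\pi^{-1}d\mu$ on $X$. So the two theta integrals contribute $\pi^2$, and the Petersson product contributes $\pi^{-1}$. The volume of $S$ for $\det Y^{-4}$ times Lebesgue measure lies in $\pi^4\QQ^\times$, by Hirzebruch--Mumford proportionality. The total constant is a non-zero rational multiple of
\[
\sqrt{-d_K}\cdot i\cdot\pi^4\cdot\pi^2\cdot\pi^{-1}\cdot\bigl(\pi^7\sqrt{d_K}\bigr)^{-1}=-\pi^{-2}.
\]
We absorb the rational factor into $\varphi'$.
\end{proof}

Let $\pi_E$ be the $\QQ$-rational representation of $\GL_2(\A_f)$ attached to $E$. Then $\Pi=\pi_E\otimes\QQ[G]$ is a representation of the finite adelic points of the similitude group $(\GL_2\times K^\times)/\mathbf G_m$ of $V$. Its restriction to $\U(V)(\A_f)$ is semisimple. From now on $\HH_!$ denotes the limit over all $\Gamma$.

\begin{lem}\label{converse}
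Let $\pi$ be an irreducible $\U(V)(\A_f)$-constituent of $\Pi_\CC$. Let $\mathcal{T}:\pi\otimes\Sch(V_f^2)\to\HH_!$ be invariant under $\U(V)(\A_f)$ and equivariant under $\GG'(\QQ)$. Then there is a unique equivariant map $\alpha:\pi\to H^1(X_\infty)$ such that $\mathcal{T}(v,\varphi)=\theta(\alpha v,\varphi)$.
\end{lem}

\begin{proof}
Uniqueness follows from the Rallis formula, as in the preceding proof. For existence, regard $\mathcal{T}$ as a $\GG'(\A_f)$-map to the cohomology of the adelic quotient. By the unramified theta correspondence, the Satake parameters of its image have base change
\begin{equation}\label{satake}
(\pi_{E,K}\otimes\chi)\boxplus|\cdot|^{1/2}\boxplus|\cdot|^{-1/2}
\end{equation}
for some $\chi$. We first show that all square-integrable harmonic $(0,2)$-forms with these parameters are sums of forms $\theta(\omega,\varphi)$. Let $\sigma$ be an irreducible constituent of the discrete representation generated by the components of such a form.

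Suppose that $\sigma$ is not cuspidal. The cuspidal constituents of $\pi_{E,K}\otimes\chi$ are conjugate self-dual and occur once in (\ref{satake}). By the Jacquet--Shalika theorem, $\sigma$ therefore has cuspidal support on the Levi subgroup $K^\times\times\U(1,1)$, and the factor on $\U(1,1)$ is a discrete series of weight $\pm2$ at infinity. Now consider the rotations in the variable $\tau_2$. The bundle $\LL^2$ contributes the weight $2$. The differential $d\bar\tau_1$ contributes $0$, each off-diagonal differential contributes $-1$, and $d\bar\tau_2$ contributes $-2$. So the components of a $(0,2)$-form have weights $1$, $0$ or $-1$. These weights do not occur in the discrete series, so the constant term vanishes, a contradiction. Thus $\sigma$ is cuspidal.

By (\ref{satake}), the partial standard $L$-function of $\sigma$ has its rightmost pole at $s=3/2$. By \cite[Thm 3.1]{JW}, see also \cite{Wu}, this implies that $\sigma$ has a non-zero theta lift to $\U(V')$ for some Hermitian plane $V'$. At a finite place, the first occurrences of $\sigma_p$ in the two even Witt towers add up to $10$ \cite{SZ}. Since $\sigma_p$ occurs for $V_p$, we get $V'_p\cong V_p$. The product formula then gives $V'\cong V$. The lift is cuspidal, since its constant term is an integral of $\sigma$ over $\GG'$. By \cite{Pr}, it has the infinitesimal character of the trivial representation.

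The components of a $(0,2)$-form lie in two types under $\U(2)\times\U(2)$, corresponding to $\Omega^+$ and $\Omega^-$. In the Fock model, the harmonics of these types are the entries of $(x^+x^{-*})_0$ and $(x^-x^{+*})_0$. They generate the corresponding isotypic subspaces under the Lie algebra of $\U(V)$ \cite[\S\S3--4]{Ho}. So a non-zero harmonic form as above has a non-zero integral against our kernel, for some $\varphi$. This integral is a cusp form of weight $\pm2$ with trivial infinitesimal character, hence a harmonic form on $X$. Thus no such form is orthogonal to all the $\theta(\omega,\varphi)$, as required.

Write $H^1(X_\infty)=\bigoplus\pi_i$ with $\pi_i$ irreducible. By Howe duality \cite{GT,Mi}, the $\U(V)(\A_f)$-coinvariants of $\pi_i\otimes\Sch(V_f^2)$ have at most one irreducible quotient. It occurs once and determines $\pi_i$. Since the space of cusp forms is semisimple, $\mathcal{T}$ is a linear combination of the maps $\theta$ on those $\pi_i$ which are isomorphic to $\pi$.
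\end{proof}

Let $W_\theta$ be the set of $\omega\in W$ such that $\theta(\omega,\varphi)\in\HH_!$ is rational for every $\QQ$-valued $\varphi$.

\begin{pro}\label{structure}
The space $W_\theta$ is a $\QQ$-structure of $W$, stable under $G$ and $F_\infty$.
\end{pro}

\begin{proof}
Let $U^+$ be the group of similitudes of $V_f$ with positive rational multiplier. It is generated by $\U(V)(\A_f)$ and $\GL_2(\QQ)^+$, and it acts on $H^1(X_\infty)$. This module is induced from the cohomology of the connected tower of modular curves. By Frobenius reciprocity and multiplicity one for $\GL_2$, evaluation at $v_0=(\text{newvector})\otimes[1]$ gives an isomorphism
\[
\Hom_{U^+}(\Pi_\CC,H^1(X_\infty))\xrightarrow{\ \cong\ }W.
\]

For $g\in\GL_2(\QQ)^+$, replacing $(x,z)$ by $(gx,gz)$ in the kernel has the same effect as replacing $Z$ by $\det(g)Z$. By Lemma \ref{converse}, the space on the left is therefore identified with the space of maps $\mathcal{T}:\Pi_\CC\otimes\Sch(V_f^2)\to\HH_!$ which are equivariant under $\GG'(\QQ)$ and satisfy
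\[
\mathcal{T}(gv,g\varphi)(Z)=\mathcal{T}(v,\varphi)(\nu(g)Z)\qquad(g\in U^+),
\]
where $\nu$ is the multiplier. The group $\GG'(\QQ)$ is generated by $\GG(\QQ)$ and the $m(a)$. So by \S\ref{sec adelic}, these conditions are preserved by $\Aut(\CC)$.

Choose finitely many $\QQ$-valued $\varphi_i$ such that $\omega\mapsto(\theta(\omega,\varphi_i))_i$ is injective on $W$. Its image is stable under $\Aut(\CC)$, hence is defined over $\QQ$. Its rational points correspond to the invariant maps $\mathcal{T}$, that is, to $W_\theta$. The group $G$ acts by rational endomorphisms of $\Pi$, so it preserves $W_\theta$.

Finally, let $x\mapsto\tilde x$ be the antilinear isometry of $V$ which changes the column $x(z_0,1)^t=(\omega_1,\omega_2)^t$ into $(-\bar\omega_1,\bar\omega_2)^t$. The substitution $(x,z,Z)\mapsto(\tilde x,-\bar z,Z^t)$ changes the kernel only by a sign, and it induces $F_\infty$ on $W$. Since $Z\mapsto Z^t$ is defined over $\QQ$, the space $W_\theta$ is stable under $F_\infty$.
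\end{proof}

\section{Proof of the main results}\label{sec proof}

Let $\det(\cdot,\cdot)$ be the determinant on the free $\CC[G]$-module $W$, relative to the basis $\eta^+,\eta^-$. Put
\[
\mathcal{R}=\pi^{-3}\,\mathbf L\cdot c^*W_\theta.
\]

\begin{pro}\label{determinant}
The space $\mathcal{R}$ consists of regulators of integral elements of $K_2(E_H)\otimes\QQ$. It is a $\QQ$-structure of $W_\RR$, stable under $\Gal(H/\QQ)$. It is free of rank $2$ over $\QQ[G]$, and the determinant of a basis lies in $\pi^{-4}\mathbf L\cdot\QQ[G]^\times$.
\end{pro}

\begin{proof}
Take $\varphi,\varphi'$ as in Proposition \ref{rallis}. For $\omega\in W_\theta$, lift $\theta(\omega,\varphi)$ to a rational class $\cc\in\HH$. By Propositions \ref{regulator} and \ref{rallis}, we have for all $\omega'\in W$
\[
\int_X\eta(\xi(\cc,\varphi'))\wedge\omega'=r_0\pi^{-2}\int\mathbf L\omega\wedge c^*\omega'=-r_0\pi^{-2}\int\mathbf Lc^*\omega\wedge\omega'.
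\]
So the regulator of the integral element $\varpi_*\xi(\cc,\varphi')$ is a non-zero rational multiple of $\pi^{-3}\mathbf Lc^*\omega$. In particular $\mathcal{R}\subset W_\RR$. By Proposition \ref{structure}, $\mathcal{R}$ is a $\QQ$-structure stable under $G$ and $F_\infty$. Both $\mathcal{R}$ and $W_\theta$ are free of rank $2$ over $\QQ[G]$, since they become so over $\CC$.

Let $\omega_1,\omega_2$ be a basis of $W_\theta$ over $\QQ[G]$. For $\sigma\in G$, the number
\[
\langle\theta(\sigma\omega_1,\varphi),\theta(F_\infty\omega_2,\varphi')\rangle
\]
is rational, being the pairing of two rational classes. Now $c^*F_\infty$ is the inversion on $G$. So by Proposition \ref{rallis}, these numbers are the coefficients of $\pi^{-2}\mathbf L\det(\omega_1,\omega_2)$, up to a common rational factor. Hence
\[
\det(\omega_1,\omega_2)\in\pi^2\mathbf L^{-1}\QQ[G]^\times.
\]
Multiplying by $(\pi^{-3}\mathbf L)^2$ gives the last assertion.
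\end{proof}

The Euler factors at $s=2$ above $\Sigma$ define an element of $\QQ[G]^\times$. So Proposition \ref{determinant} gives the same determinant with the full values $L(E/K,\chi,2)$.

\begin{proof}[Proof of Theorem \ref{beilinson}]
Put $\tilde G=\Gal(H/\QQ)$. Choose a $\tilde G$-stable space $\mathcal{P}$ of integral elements which maps isomorphically onto $\mathcal{R}$. Write $\mathcal{R}=u(W_\QQ)$, where $u$ is an $\RR[\tilde G]$-automorphism of $W_\RR$. For an irreducible representation $\rho$ of $\tilde G$, let $u_\rho$ be the determinant of $u$ on $\Hom_{\tilde G}(\rho,W)$.

If $\rho$ is induced from $\chi$ and has dimension $2$, then $u_\rho$ is the determinant of $u$ on the $\chi$-eigenspace. By Proposition \ref{determinant},
\[
u_\rho=r_\rho\,\pi^{-4}L(E\otimes\rho,2),
\]
where the $r_\rho$ are non-zero algebraic numbers, permuted by Galois conjugation in the same way as the $\rho$.

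If $\rho$ has dimension $1$, it has order at most $2$. We then replace the $\rho$-part of $\mathcal{P}$ by the line given by Beilinson's theorem for the quadratic twist $E\otimes\rho$ \cite{SS,Br1}. This gives $u_\rho\in\pi^{-2}L(E\otimes\rho,2)\,\QQ^\times$.

Let $G_F=\Gal(H/F)$ and $\mathcal{P}_{E/F}=\mathcal{P}^{G_F}$. By Galois descent, this is a space of integral elements on $E_F$. Its regulator is a $\QQ$-structure of $W_\RR^{G_F}=H^1(E_F(\CC),\RR)^-$, with determinant $\prod_\rho u_\rho^{\dim\rho^{G_F}}$. The exponents are constant on Galois orbits, so this product lies in $\pi^{-2d}L(E/F,2)\,\QQ^\times$. We conclude by (\ref{fe}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose integral elements $\xi_1,\xi_2$ whose regulators form a basis of $\mathcal{R}$ over $\QQ[G]$. After multiplying $\xi_1$ by an element of $\QQ[G]^\times$, we have
\[
\chi\bigl(\det(\reg\xi_1,\reg\xi_2)\bigr)=\pi^{-4}L(E/K,\chi,2)
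\]
for all $\chi$. Suitable integer multiples of $\xi_1,\xi_2$ give divisors $\ell_1,\ell_2\in\mathcal{A}_{E/H}$. Apply (\ref{regE}) on each component of $E(\CC)\times G$.
\end{proof}

\begin{proof}[Proof of the corollary]
Take a basis of $\mathcal{P}_{E/F}$, scaled so that the associated divisors $\ell_i$ lie in $\mathcal{A}_{E/F}$. The space $H^1(E_F(\CC),\QQ)^-$ has a basis consisting of one copy of $\eta^-$ for each archimedean place and one copy of $\eta^+$ for each complex place. Express the regulators in this basis by (\ref{regE}), and use Theorem \ref{beilinson} and (\ref{fe}).
\end{proof}

\section*{Further remarks and open questions}

We have not proved the conjecture over an arbitrary number field, and two features of the argument limit it. First, the Rallis formula produces only conjugate self-dual $L$-functions. This is why we reach the ring class characters of $K$ and not all its ray class characters. Second, Serre duality is bilinear, so it computes determinants of size two. Artin representations of larger dimension would require another source of relations.

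Our construction gives no upper bound for the rank of $H^2_{\mathcal{M}/\ZZ}(E_F,\QQ(2))$, so it does not yield the strong form of the conjecture.

The symbols on $X$ are built from functions with zeros and poles at cusps and at points with complex multiplication by $K$. However, we have not estimated the levels or the orders of poles which occur in Proposition \ref{generation}. An effective version would give explicit divisors, for instance over the cubic field of discriminant $-23$. It might also allow one to compare the rational number in Theorem \ref{main} with the Bloch--Kato conjecture.

\end{document}
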